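\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Cp}{\operatorname{cap}}
\newcommand{\tm}{t_{\rm mix}}

\title{\bf Hitting Time Distributions and Cut-off for Reversible Processes in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend two consequences of Keilson's theorem, the concentration and the asymptotic normality of hitting times, to two-dimensional state spaces. It follows that Peres' product condition is necessary and sufficient for total variation cut-off for random walks with arbitrary holding times on planar graphs of bounded vertex and face degrees. The same is true for Brownian motion on the two-sphere with an arbitrary metric. On a closed orientable surface of genus $p$, equilibrium is reached in at most $2^p$ abrupt steps, and this number is attained.
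\end{abstract}

{\bf Running head} Hitting times and cut-off in dimension two

\section{Introduction}

This paper studies how long a reversible Markov process on a two-dimensional state space takes to hit a set, and how long it takes to reach equilibrium. In dimension one both questions are governed by a theorem of Karlin and McGregor \cite{km} and Keilson \cite{ke}. Write $T_A$ for the hitting time of $A$.

\begin{thm}\label{kei}
Take an irreducible birth and death process on $\{0,\dots,n\}$. Let $-\lambda_1>\dots>-\lambda_n$ be the eigenvalues of its generator killed at $n$. Then
$$\E_0e^{-sT_n}=\prod_{\nu=1}^n\frac{\lambda_\nu}{s+\lambda_\nu},\qquad s\ge0.$$
\end{thm}

Gong and Mao \cite{gm} carried this formula over to $\Z_+$ when $\infty$ is an exit or entrance boundary, and used it to identify the fastest strong stationary time. The applications to cut-off use two of its consequences. The first is
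\begin{equation}\label{one}
\Var_0T_n\le \E_0T_n/\lambda_1 .
\end{equation}
The second is that $T_n$ is asymptotically normal when $\lambda_1^2\Var_0T_n\to\infty$.

Let $X$ be reversible, with semigroup $P_t$, stationary law $\pi$ and spectral gap $\lambda$. Put
$$d_x(t)=\sup_S|P_t(x,S)-\pi(S)|,\qquad t_x(\eps)=\inf\{t:d_x(t)\le\eps\},$$
and $t(\eps)=\sup_xt_x(\eps)$, $\tm=t(1/4)$. A sequence of processes has a \emph{cut-off} if $t(\eps)/t(1-\eps)\to1$ for every $\eps\in(0,1)$. The first eigenfunction gives $t(\eps)\ge\lambda^{-1}\log(1/2\eps)$, so a cut-off forces the \emph{product condition} $\lambda\tm\to\infty$. Peres proposed that the converse holds in natural classes of processes. An example of Aldous shows that it fails in general (see \cite[Chapter 18]{lp}).

Diaconis and Saloff-Coste \cite{dsc} deduced the converse for birth and death chains, in separation, from \eqref{one}. Ding, Lubetzky and Peres \cite{dlp} proved it in total variation. Basu, Hermon and Peres \cite{bhp} reached trees and certain chains with bounded jumps on a line. In another direction, Salez proved it for exclusion with reservoirs \cite{s1} and for non-negatively curved diffusions \cite{s2}. Pedrotti and Salez \cite{ps} obtain cut-off from a stronger condition, a Poincar\'e inequality for the law at every time. To our knowledge, the criterion was not known for a class of two-dimensional spaces without a curvature assumption.

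We treat three cases.
\begin{description}
\item[Case I: a general finite reversible chain.] For a connected set $A$ we prove
$$\Var_xT_A\le\frac{2}{\lambda_A}\E_xT_A+\frac\kappa2\,\E_\pi T_A$$
and a Berry--Esseen bound (Theorems \ref{var} and \ref{clt}). Here $\lambda_A$ is the Dirichlet eigenvalue. The number $\kappa$, defined in \eqref{kappa}, measures the resistance of the cycles and vanishes on trees. We deduce a bound on the mixing window whose dependence on $\kappa$ is sharp (Theorem \ref{win}).
\item[Case II: planar graphs.] Suppose that the degrees, the ratios of conductances and the lengths of all faces but one are bounded. Then, for arbitrary holding times, cut-off is equivalent to the product condition (Theorem \ref{pla}). We also find the cut-off time, and the profile when the window is much larger than $1/\lambda$.
\item[Case III: closed orientable surfaces.] For Brownian motion with any metric on a surface of genus $p$, almost all of the decrease of $d_x$ takes place in $2^p$ intervals of length $O(\sqrt{\tm/\lambda})$ (Theorem \ref{sur}). So Peres' criterion holds on every two-sphere. The number $2^p$ is attained (Example \ref{gen}).
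\end{description}
We do not obtain a product formula, and we do not treat cut-off in separation.

On a line or a tree, the path to the target runs through cut points, which split the hitting time into independent pieces. In dimension two there are no such points. We replace them by the level sets of the Green function. On a simply connected space these are connected, so the length--area method bounds the oscillation of the mean hitting time along them.

We close the introduction with the notation for chains. Let $Q=(q_{yz})$ be an irreducible generator on a finite set $E$, reversible for $\pi$. Its graph has an edge $e=\{y,z\}$ of conductance $c_e=\pi_yq_{yz}$ whenever $q_{yz}>0$. The Dirichlet form is
$$D(f,h)=\pi(-fQh)=\sum_ec_e\nabla_ef\,\nabla_eh,\qquad D(f)=D(f,f).$$
Let $\lambda_A$ be the infimum of $D(f)/\pi(f^2)$ over $f$ vanishing on $A$. By the Cauchy--Schwarz inequality, $\lambda_A\ge\lambda\pi(A)$. A family $\mathscr C$ of simple cycles is \emph{generating} if every cycle is a sum modulo $2$ of members of $\mathscr C$. Define
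\begin{equation}\label{kappa}
\kappa=\min_{\mathscr C\text{ generating}}\ \max_e\sum_{\gamma\in\mathscr C,\ \gamma\ni e}r(\gamma),\qquad r(\gamma)=\sum_{e\in\gamma}\frac1{c_e}.
\end{equation}
We write $\partial U$ for the set of edges between $U$ and $U^c$.

Section 2 contains the variance bound and Section 3 the normal approximation. Section 4 applies them to cut-off and settles Case II. Section 5 deals with surfaces.

\section{The finite state space}

Fix a non-empty connected set $A\ne E$, put $T=T_A$, and let $\mathscr K$ be the space of functions vanishing on $A$. For a measure $\mu\ge0$ on $A^c$, set
$$V_\mu=\int_0^T\frac{\mu}{\pi}(X_s)\,ds,\qquad G\mu(y)=\E_yV_\mu .$$
Then $G\mu\in\mathscr K$ and $D(G\mu,f)=\mu(f)$ for $f\in\mathscr K$. Let $B(\mu)$ be the least $B$ such that $\mu(f^2)\le BD(f)$ on $\mathscr K$. If $\mu$ is the restriction of $\pi$, then $V_\mu=T$ and $B(\mu)=1/\lambda_A$.

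Let $f\in\mathscr K$ be supported in $U$. Since $\mu(f)^2\le\mu(U)B(\mu)D(f)$,
\begin{equation}\label{basic}
D(f)\le\mu(f)\quad\Longrightarrow\quad\mu(f)\le B(\mu)\mu(U).
\end{equation}
In particular $D(G\mu)=\mu(G\mu)\le B(\mu)\mu(A^c)$.

Let $\mathscr C$ attain \eqref{kappa}, and put $\osc_\gamma f=\max_\gamma f-\min_\gamma f$. The parity argument in the next lemma is that of Babson and Benjamini \cite{bb} and Tim\'ar \cite{ti}.

\begin{lem}\label{cyc}
{\rm(i)} $\sum_{\gamma\in\mathscr C}(\osc_\gamma f)^2\le\frac\kappa4D(f)$.

{\rm(ii)} Let $U$ and $U^c$ be connected. For $e\in\partial U$, let $f_e$ lie between the values of $f$ at the two ends of $e$. Then
$$\max_ef_e-\min_ef_e\le\sum_{\gamma\in\mathscr C,\ \gamma\cap\partial U\neq\emptyset}\osc_\gamma f .$$
\end{lem}

\begin{proof}
(i) We have
$$(\osc_\gamma f)^2\le\frac14\Big(\sum_{e\in\gamma}|\nabla_ef|\Big)^2\le\frac{r(\gamma)}4\sum_{e\in\gamma}c_e(\nabla_ef)^2.$$
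Now sum over $\gamma$.

(ii) Suppose not. Then some $\xi\in(\min f_e,\max f_e)$ lies in none of the intervals $[\min_\gamma f,\max_\gamma f]$ with $\gamma\in\mathscr C$ meeting $\partial U$. Split $\partial U$ into $F_1=\{e:f_e<\xi\}$ and the rest $F_2$. Both parts are non-empty, and no member of $\mathscr C$ meets both.

Every cycle has an even number of edges in $\partial U$. So each member of $\mathscr C$, and hence every cycle, has an even number of edges in $F_1$. But joining an edge of $F_1$ to an edge of $F_2$, by one path in $U$ and one in $U^c$, gives a cycle with exactly one edge in $F_1$.
\end{proof}

\begin{lem}\label{lev}
Let $\nu$ be a probability measure on $A^c$, $g=G\nu$, and $U_a=\{g>a\}$ for $a>0$.
\begin{description}
\item[(i)] $U_a^c$ is connected, and so is the complement of each component of $U_a$.
\item[(ii)] $\sum_{e\in\partial U_a}c_e|\nabla_eg|\le1$, and $D(\Psi\circ g)\le\int_0^\infty\Psi'(a)^2da$ for Lipschitz $\Psi$.
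\item[(iii)] $\pi(U_a)\le1/(a\lambda_A)$.
\end{description}
\end{lem}

\begin{proof}
(i) A component $S$ of $U_a^c$ not containing $A$ would satisfy $0>D(g,1_S)=\nu(S)$. So $U_a^c$ is connected. Every component of $U_a$ is adjacent to it, which gives the second claim.

(ii) The sum equals $D(g,1_{U_a})=\nu(U_a)$. Also
$$(\nabla_e(\Psi\circ g))^2\le|\nabla_eg|\int_0^\infty\Psi'(a)^2\,1_{\{e\in\partial U_a\}}\,da.$$
Multiply by $c_e$ and sum over $e$.

(iii) By (ii), $\lambda_Aa^2\pi(U_a)\le D(g\wedge a)\le a$.
\end{proof}

Interpolate $g$ linearly along the edges, and let $\theta_e(a)$ be the fraction of the edge $e$ on which $g>a$. The next estimate is the main step.

\begin{prop}\label{key}
Let $g$ be as above, $w=G\mu$, and $F(a)=\sum_e\theta_e(a)c_e(\nabla_ew)^2$. For every interval $I\subset(0,\infty)$,
$$\int_IF(a)\,da\le B(\mu)\int_I\mu(U_a)\,da+\frac\kappa4D(w).$$
\end{prop}

\begin{proof}
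a) Fix $a$ which is not a value of $g$, and a component $U$ of $U_a$. For $e=\{y,z\}\in\partial U$ with $y\in U$, put
$$w_e=w(y)-\theta_e(a)(w(y)-w(z)).$$
Let $k=\max_ew_e$ and $f=(w-k)1_U$. Let $F_U$ be the part of $F(a)$ that comes from edges with an end in $U$. Then
$$\mu(f)=D(w,f)=F_U+\sum_{e\in\partial U}c_e(w(y)-w(z))(w_e-k).$$
If $w(y)>k$ on an edge of $\partial U$, then $w(z)\le w_e\le k$. It follows, edge by edge, that $D(f^+)\le D(w,f^+)=\mu(f^+)$. So $\mu(f)\le\mu(f^+)\le B(\mu)\mu(U)$ by \eqref{basic}.

Lemmas \ref{cyc}(ii) and \ref{lev}(i) give $0\le k-w_e\le H(a)$, where
$$H(a)=\sum_{\gamma\in\mathscr C}(\osc_\gamma w)\,1_{\{\min_\gamma g<a<\max_\gamma g\}}.$$
Summing over $U$, we get
$$F(a)\le B(\mu)\mu(U_a)+J(a)H(a),\qquad J(a)=\sum_{e\in\partial U_a}c_e|\nabla_ew|.$$

b) By Lemma \ref{lev}(ii) and the Cauchy--Schwarz inequality,
$$J(a)^2\le\sum_{e\in\partial U_a}c_e(\nabla_ew)^2/|\nabla_eg|.$$
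The set of $a$ with $e\in\partial U_a$ has length $|\nabla_eg|$, so $\int_0^\infty J^2\le D(w)$. Put $\Psi(a)=\int_0^aJ$. Then $D(\Psi\circ g)\le D(w)$, and Lemma \ref{cyc}(i) yields
$$\int_0^\infty JH=\sum_{\gamma\in\mathscr C}\osc_\gamma w\cdot\osc_\gamma(\Psi\circ g)\le\frac\kappa4D(w).\qedhere$$
\end{proof}

\begin{thm}\label{var}
For every connected set $A$ and all $x$ and $\mu$,
\begin{equation}\label{vmu}
\Var_xV_\mu\le2B(\mu)\,\E_xV_\mu+\frac\kappa2D(G\mu).
\end{equation}
In particular,
\begin{equation}\label{vT}
\Var_xT_A\le\frac2{\lambda_A}\E_xT_A+\frac\kappa2\,\E_\pi T_A .
\end{equation}
\end{thm}

\begin{proof}
We may assume $x\notin A$. Let $w=G\mu$ and $g=G\delta_x$, so that $G\mu'(x)=\mu'(g)$ for every measure $\mu'$. The martingale
$$Y_t=w(X_{t\wedge T})-w(x)+\int_0^{t\wedge T}\frac\mu\pi(X_s)\,ds$$
has $Y_\infty=V_\mu-\E_xV_\mu$ and $\langle Y\rangle_\infty=V_{\mu'}$, where
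\begin{equation}\label{mup}
\mu'_y=\sum_{e\ni y}c_e(\nabla_ew)^2,\qquad y\notin A.
\end{equation}
For $e=\{y,z\}$ we have $\int_0^\infty\theta_e=(g(y)+g(z))/2$. Therefore
$$\Var_xV_\mu=\mu'(g)=2\int_0^\infty F.$$
Since $\int_0^\infty\mu(U_a)\,da=\mu(g)=\E_xV_\mu$, Proposition \ref{key} gives \eqref{vmu}. When $\mu$ is the restriction of $\pi$, we have $D(w)=\pi(w)=\E_\pi T$.
\end{proof}

The bound does not involve the number of states, so it passes to denumerable chains. No discreteness of the spectrum is needed.

\begin{cor}
Let $X$ be irreducible, reversible and positive recurrent on a denumerable set. Suppose that its graph is an increasing union of finite connected graphs whose constants \eqref{kappa}, computed with the conductances of $X$, are at most $\kappa<\infty$. If $A$ is finite and connected and $\lambda_A>0$, then \eqref{vT} holds. In particular $T_A/\E_xT_A\to1$ in $L^2$ whenever $\E_xT_A\to\infty$.
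\end{cor}

\begin{proof}
By recurrence, the Green functions $G\delta_y(z)$ of the finite networks converge to that of the whole network \cite[Chapter 9]{lyp}. Let $\mu$ be the restriction of $\pi$ to a finite subset of $A^c$. Each term of \eqref{vmu} is a continuous function of finitely many values of the Green function. So \eqref{vmu} holds in the limit, and there $B(\mu)\le1/\lambda_A$. Let the finite set increase to $A^c$ and use monotone convergence.
\end{proof}

\section{The limit distribution}

We return to the finite case. The quadratic variation $V_{\mu'}$ is again a functional to which \eqref{vmu} applies, and this gives a central limit theorem. Step b) below is a network form of an inequality of Maz'ya and Verbitsky \cite{mv}. Let $\Phi$ be the standard normal distribution function.

\begin{thm}\label{clt}
Let $A$ be connected and $x\notin A$. Put $\sigma^2=\Var_xT_A$ and $\ell^2=\lambda_A^{-2}+\kappa\,\E_\pi T_A$. There is a universal constant $C$ such that
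$$\sup_{c\in\R}\big|\P_x(T_A\le\E_xT_A+c\sigma)-\Phi(c)\big|\le C(\ell/\sigma)^{2/5}.$$
\end{thm}

\begin{proof}
Let $w(y)=\E_yT$, and let $Y$ and $\mu'$ be as in the proof of Theorem \ref{var}.

a) We show that $|\nabla_ew|\le\ell$ for every edge $e$ not inside $A$. If $e$ lies on a cycle, it lies on a member of $\mathscr C$. Then $1/c_e\le\kappa$, and $(\nabla_ew)^2\le\kappa D(w)\le\ell^2$. If $e$ is a bridge, one of its two sides $S$ is disjoint from $A$, and
$$c_e|\nabla_ew|=D(w,1_S)=\pi(S)\le D(1_S)/\lambda_A=c_e/\lambda_A.$$

b) We show that $B(\mu')\le256\ell^2$. For non-empty $S\subset A^c$ let
$$\Cp(S)=\min\{D(f):f\in\mathscr K,\ f|_S=1\},\qquad b=1/\Cp(S).$$
The minimizer multiplied by $b$ is the potential $g$ of a probability measure on $S$. It satisfies $0\le g\le b$, with $g=b$ on $S$. So $\theta_e(a)\ge1-a/b$ for $0<a<b$ on edges with an end in $S$. By Proposition \ref{key} and Lemma \ref{lev}(iii),
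$$\frac b{16}\mu'(S)\le\int_{b/2}^bF\le\frac{\log2}{\lambda_A^2}+\frac\kappa4D(w)\le\ell^2.$$
Thus $\mu'(S)\le16\ell^2\Cp(S)$.

For $f\in\mathscr K$ and $k\in\Z$, put $f_k=(|f|-2^{k-1})^+\wedge2^{k-1}$. Then $\Cp(|f|\ge2^k)\le4^{1-k}D(f_k)$ and $\sum_kD(f_k)\le D(f)$. Hence
$$\mu'(f^2)\le\sum_k4^{k+1}\mu'(|f|\ge2^k)\le256\ell^2D(f).$$

c) We have $\mu'(A^c)\le2D(w)$. So \eqref{vmu}, applied to $\mu'$, gives
$$\Var_x\langle Y\rangle_\infty\le512\ell^2\sigma^2+256\ell^4.$$
By a), $\E_x\sum_t|\Delta Y_t|^4\le\ell^2\sigma^2$. Haeusler \cite{ha} proved that a square integrable martingale $Z$ with $Z_0=0$ satisfies
$$\sup_c|\P(Z_\infty\le c)-\Phi(c)|\le C\Big(\E\sum_t|\Delta Z_t|^4+\E(\langle Z\rangle_\infty-1)^2\Big)^{1/5}.$$
Apply this to $Z=Y/\sigma$ when $\ell\le\sigma$. Otherwise the claim is trivial.
\end{proof}

\section{Application to the cut-off phenomenon}

Mixing is equivalent to hitting all large sets \cite{bhp}, and for a fixed starting point one worst set can be used \cite{he}. We need this set to be connected. The following version holds for every finite reversible chain.

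\begin{prop}\label{red}
Fix $x$, let $m(y)=\E_yT_x$, and define $b$ by $\pi((m-b)^+)=2/\lambda$. Then $\{m\ge b\}$ has a connected component $A$ with $\pi(A)>1/2$. For all $s,t\ge0$,
\begin{equation}\label{hm}
\P_x(T_A>t+s)\le d_x(t)+e^{-\lambda s/2},\qquad d_x(t+s)\le\P_x(T_A>t)+5e^{-\lambda s}.
\end{equation}
\end{prop}

\begin{proof}
We use the identity $D(m,f)=\pi(f)-f(x)$, valid for all $f$.

a) If $b\le0$, then $A=E$. Let $b>0$, so that $x\notin\{m\ge b\}$. For a component $S$ of this set, $f=(m-b)1_S$ satisfies $D(f)\le D(m,f)=\pi(f)$. As in \eqref{basic},
$$\pi(f)\le\frac{\pi(S)}{\lambda_{S^c}}\le\frac{\pi(S)}{\lambda(1-\pi(S))}.$$
If every component had $\pi(S)\le1/2$, summing would give $\pi((m-b)^+)<2/\lambda$. So $A$ exists, and $\lambda_A\ge\lambda/2$.

b) Put $T=T_A$ and $w(y)=\E_yT$, and let $\nu$ be the law of $X_T$ under $\P_x$. We claim that
\begin{equation}\label{en}
|\nu(f)-\pi(f)|^2\le4D(f)/\lambda\qquad\text{for all }f.
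\end{equation}
The function $\bar f(y)=\E_yf(X_T)$ is $D$-orthogonal to $\mathscr K$. Both $f-\bar f$ and $(m-b)\wedge0$ belong to $\mathscr K$. Since $\nu(f)=\bar f(x)$,
$$\pi(f)-\nu(f)=D((m-b)^+,\bar f)+D(w,f-\bar f).$$
Here $D((m-b)^+)\le\pi((m-b)^+)$ and $D(w)\le\pi(A^c)/\lambda_A\le1/\lambda$. Also $D(\bar f)+D(f-\bar f)=D(f)$. The Cauchy--Schwarz inequality gives \eqref{en}.

c) Let $f=1_S-\pi(S)$ and $r\ge3/(2\lambda)$. By the spectral theorem,
$$\pi|QP_rf|\le\tfrac12\lambda e^{-\lambda r},\qquad D(|QP_rf|)\le\tfrac14\lambda^3e^{-2\lambda r}.$$
So $\nu|QP_rf|\le\frac32\lambda e^{-\lambda r}$ by \eqref{en}. Integrating in $r$, we get for $s\ge3/(2\lambda)$
$$\nu\Big(\sup_{r\ge s}|P_rf|\Big)\le\tfrac32e^{-\lambda s}.$$
The strong Markov property at $T$ gives the second inequality in \eqref{hm}. For smaller $s$ its right side exceeds $1$. The first inequality follows from the Markov property at time $t$ and $\P_\pi(T>s)\le e^{-\lambda_As}$.
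\end{proof}

With this set $A$, put $\tau=\E_xT_A$ and $\sigma^2=\Var_xT_A$. Introduce the dimensionless number
$$K=\lambda\kappa\,(1-\max_y\pi_y).$$
Constants $C_\eps$ depend on $\eps$ only.

\begin{thm}\label{win}
Every finite irreducible reversible chain has the following properties.
\begin{description}
\item[(i)] For $0<\eps<1$, $\ |t_x(\eps)-\tau|\le C_\eps\big(\sqrt{\tau/\lambda}+\lambda^{-1}\log(2+K)\big)$.
\item[(ii)] For $0<\eps<1/2$,
$$t(\eps)-t(1-\eps)\le C_\eps\big(\sqrt{\tm/\lambda}+\lambda^{-1}\log(2+K)\big).$$
The same holds with $t_x$ and $t_x(1/4)$ in place of $t$ and $\tm$.
\item[(iii)] Along a sequence of chains with bounded $K$, there is a cut-off if and only if $\lambda\tm\to\infty$. If $\lambda\sigma\to\infty$, then $d_x(\tau+c\sigma)\to1-\Phi(c)$ for every $c\in\R$. If $\lambda\sigma$ is bounded, then $t_x(\eps)=\tau+O(1/\lambda)$.
\end{description}
\end{thm}

\begin{proof}
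a) Since $\pi(A)>1/2$, we have $\pi(A^c)\le1-\max\pi$. So $\kappa\,\E_\pi T\le2K/\lambda^2$, and
\begin{equation}\label{sig}
\sigma^2\le4\tau/\lambda+K/\lambda^2,\qquad\ell^2\le(4+2K)/\lambda^2 .
\end{equation}

b) We claim that
\begin{equation}\label{L1}
\E_x|T-\tau|\le\sqrt{4\tau/\lambda+2/\lambda^2}+8\lambda^{-1}\log(1+K).
\end{equation}
By \eqref{sig} we may assume $\kappa>0$ and $x\notin A$. Let $g=G\delta_x$, $A'=\{g\le\kappa\}$ and $T'=T_{A'}\le T$. By Lemma \ref{lev}, $A'$ is connected and its complement has mass at most $2/(\lambda\kappa)$. So \eqref{vT} gives $\Var_xT'\le4\tau/\lambda+2/\lambda^2$.

The Green functions for $A$ and $A'$ with pole $x$ differ by $\E_\cdot\,g(X_{T'})\le g\wedge\kappa$. Therefore
$$\E_x(T-T')\le\int_0^\kappa\min\Big\{1-\max\pi,\frac2{\lambda a}\Big\}da\le\frac4\lambda\log(1+K).$$
This proves \eqref{L1}.

c) Part (i) follows from \eqref{hm}, \eqref{L1} and Markov's inequality. Taking $\eps=1/4$ in it gives $\tau\le2t_x(1/4)+C\lambda^{-1}\log(2+K)$, and (ii) follows for $t_x$. To get (ii) for $t$, choose $x$ attaining $t(\eps)$.

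The criterion in (iii) follows from (ii) and the necessity noted in Section 1. The last two claims follow from \eqref{hm}, combined with \eqref{sig} and Theorem \ref{clt} in the first case and with Chebyshev's inequality in the second.
\end{proof}

It remains to bound $K$. For planar graphs this uses the circle packing argument of Spielman and Teng \cite{st}, here with arbitrary vertex masses.

\begin{thm}\label{pla}
Consider a finite connected plane graph with degrees at most $d$, in which all faces except possibly one have length at most $L$. For adjacent $y,z$ let
$$q_{yz}=k_{yz}/m_y,\qquad 1\le k_{yz}=k_{zy}\le\rho,$$
where the numbers $m_y>0$ are arbitrary. Then $K\le64\,dL\rho$. So for fixed $d,L,\rho$, a sequence of such chains has a cut-off if and only if $\lambda\tm\to\infty$, and all of Theorem \ref{win}{\rm(iii)} applies.
\end{thm}

\begin{proof}
a) Take the boundaries modulo $2$ of the faces other than the exceptional one, and split each into edge-disjoint simple cycles. These cycles form a generating family that covers each edge at most twice. So $\kappa\le2L/c_{\min}$. It suffices to show $\lambda(1-\max\pi)\le32\,d\,c_{\max}$.

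b) If some $\pi_o\ge1/2$, the test function $1_{\{o\}}$ gives $\lambda(1-\pi_o)\le2d\,c_{\max}$.

Otherwise, use Koebe's theorem to represent the vertices by caps on the unit sphere with disjoint interiors, adjacent vertices having tangent caps. Pick an interior point $v_y$ of each cap. A probability measure on the sphere whose atoms are all smaller than $1/2$ can be centred by a M\"obius map \cite{de}. So we may assume $\sum_y\pi_yv_y=0$.

A cap of chordal radius $r_y$ covers the fraction $r_y^2/4$ of the sphere, so $\sum r_y^2\le4$. For adjacent vertices, $|v_y-v_z|\le2r_y+2r_z$. The Poincar\'e inequality for the three coordinates of $v$ now gives
$$\lambda\le\sum_{e=\{y,z\}}c_e|v_y-v_z|^2\le8d\,c_{\max}\sum_yr_y^2\le32\,d\,c_{\max}.\qedhere$$
\end{proof}

The theorem covers simple random walk, and all its time changes, on bounded degree triangulations of the sphere or the disc and on simply connected unions of lattice squares. The next example, a variant of that of Aldous, shows that two long faces cannot be allowed.

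\begin{exa}
Let $4$ divide $n$. On the cycle $\Z_n$ take $q_{i,i\pm1}=1/m_i$, with $m_0=1$ and $m_i=2i^{-2}+(n-i)^{-2}$ for $0<i<n$. Then $\pi_0>1/6$. Hardy's inequality gives $\lambda\ge\lambda_{\{0\}}\ge1/12$, and the test function $1_{\{0\}}$ gives $\lambda=O(1)$. So $K=O(n)$. Since $d_0(s)\le2e^{-\lambda s}$, the inequalities \eqref{hm} hold for $T=T_0$, with other constants.

The mean hitting time is
$$w(i)=n^{-1}\sum_k(i\wedge k)(n-i\vee k)m_k\le(2-i/n)(1+\log n),$$
and $w(i)=(2-i/n)\log n+O(1)$ for $n/4\le i\le3n/4$. Start at $x=n/2$. The exit time of $(n/4,3n/4)$ has bounded mean, and conditioning at that time gives
$$\E_x|T-\E_xT|\ge\tfrac14\log n-O(1).$$
Also $\E_xT^2\le2w(x)\max w\le(6+o(1))\log^2n$. By the Paley--Zygmund inequality, $\P_x(T>\delta\log n)>1/3$ for some $\delta>0$ and all large $n$. So $\lambda t_x(1/4)$ is of order $\log n$.

If $t_x(\eps)-t_x(1-\eps)=o(\log n)$ for all $\eps$, then $T/t_x(1/4)\to1$ in probability and hence in $L^1$. This is impossible. So there is no cut-off from $x$, and the term $\log(2+K)$ in the bound for $t_x$ cannot be replaced by $o(\log K)$.
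\end{exa}

\section{Closed surfaces}

Let $M$ be a closed connected orientable surface of genus $p$ with a smooth Riemannian metric, and let $X$ have generator $\Delta$. Write $dv$ for the area element and $|S|$ for the area of $S$. The stationary law is $dv/|M|$. Hersch \cite{hs} for $p=0$, and Yang and Yau \cite{yy} in general, proved that
\begin{equation}\label{yy}
\lambda|M|\le C_0(p+1)
\end{equation}
with a universal constant $C_0$.

We first give the continuous form of Theorem \ref{var}.

\begin{lem}\label{disc}
Let $W$ be planar Brownian motion with generator $\Delta$, started at the centre of the unit disc, and let $\zeta$ be its exit time. Let $\rho\ge0$ be bounded and measurable, with $\int f^2\rho\le B\int|\nabla f|^2$ for $f\in H_0^1$. Then $V=\int_0^\zeta\rho(W_s)ds$ satisfies
$$\Var V\le2B\,\E V+B\int\rho .$$
\end{lem}

\begin{proof}
Let $w\in H_0^1$ solve $-\Delta w=\rho$, and let $g$ be the Green function with pole $0$. Put $U_a=\{g>a\}$ and $F(a)=\int_{U_a}|\nabla w|^2$. Since $\E V^2=2\int g\rho w$ and $-\Delta w^2=2\rho w-2|\nabla w|^2$,
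$$\Var V=2\int g|\nabla w|^2=2\int_0^\infty F.$$
Let $k$ be the maximum of $w$ on the circle $\partial U_a$, and $J(a)=\int_{\partial U_a}|\nabla w|$. On this circle $k-w\le J(a)/2$. Green's formula, and the argument of \eqref{basic} for $(w-k)^+1_{U_a}$, give
$$F(a)=\int_{U_a}(w-k)\rho+\int_{\partial U_a}(w-k)\,\partial_nw\le B\int_{U_a}\rho+\tfrac12J(a)^2.$$
As $\int_{\partial U_a}|\nabla g|=1$, the Cauchy--Schwarz inequality and the coarea formula give $\int_0^\infty J^2\le\int|\nabla w|^2\le B\int\rho$. Now integrate in $a$.
\end{proof}

\begin{thm}\label{sur}
Let $x\in M$ and $0<\eps<1$. There are at most $2^p$ intervals, each of length at most $C_{p,\eps}\sqrt{\tm/\lambda}$, such that the total decrease of $d_x$ outside their union is at most $\eps$.

In particular, for every metric on the two-sphere and $\eps<1/2$,
$$t(\eps)-t(1-\eps)\le C_\eps\sqrt{\tm/\lambda}.$$
So a sequence of Riemannian two-spheres has a cut-off if and only if $\lambda\tm\to\infty$.
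\end{thm}

\begin{proof}
a) \emph{The target set.} Let $m$ solve $D(m,f)=\pi(f)-f(x)$ for Lipschitz $f$. It is smooth off $x$ and tends to $-\infty$ logarithmically at $x$. Choose a regular value $b$ with $2/\lambda\le\pi((m-b)^+)\le3/\lambda$. Then $\{m\ge b\}$ is a compact surface with smooth boundary, and it does not contain $x$.

The proof of Proposition \ref{red} applies to this $m$ and $b$. (One gets \eqref{en} first for smooth $f$, and then for Lipschitz $f$ by approximation.) So some component $A$ has $\pi(A)>1/2$ and satisfies \eqref{hm}. Put $T=T_A$ and $\tau=\E_xT$. Since $P_{\tm}(y,A)\ge1/4$ for all $y$, we have $\tau\le4\tm$. Recall also that $1/\lambda\le\tm/\log2$.

b) \emph{The Green function.} Let $\Omega$ be the component of $M\setminus A$ containing $x$, and let $g$ be its Green function for $dv$ with pole $x$. The set $M\setminus\Omega$ is connected, so $\chi(\Omega)\ge1-2p$. The critical points of a harmonic function have negative index. By the Poincar\'e--Hopf theorem, $g$ has at most $1-\chi(\Omega)\le2p$ of them.

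Let $S_a$ be the first time at which $g(X)\le a$, so that $S_0=T$. For regular $a$, the point $X_{S_a}$ has density $|\nabla g|$ on $\{g=a\}$. Since $\int|\nabla(g\wedge a)|^2dv=a$, we have
\begin{equation}\label{area}
\E_xS_a=\int_a^\infty|\{g>s\}|\,ds,\qquad|\{g>s\}|\le\frac2{\lambda s}.
\end{equation}

Fix $R\ge4$. For each critical value $c$, remove $[c/2R,2c]$ from $(0,\infty)$. What remains is a union of intervals $(a_i,b_i)$, $0\le i\le k\le2p$, with
$$\infty=b_0>a_0>b_1>\dots>b_k>a_k=0.$$
For $i\ge1$ the interval $[a_i,Rb_i]$ contains no critical value. Write
$$T=S_{a_0}+\sum_{i=1}^k(S_{a_i}-S_{b_i})+Z.$$
Then $Z\ge0$, and $\E_xZ\le4p\lambda^{-1}\log(4R)$ by \eqref{area}. The set $\{g>a_0\}$ is conformally a disc. By conformal invariance and Lemma \ref{disc},
$$\Var_xS_{a_0}\le(4\tau+2|M|)/\lambda .$$

c) \emph{The tubes.} Fix $i\ge1$ and put $h=Rb_i$. Call the components $N$ of $\{a_i\le g\le h\}$ tubes. With $y=g$ and its conjugate function as coordinates, $N$ is conformally the flat cylinder $(\R/\phi_N\Z)\times[a_i,h]$. Let $N_i$ be the tube containing $X_{S_{b_i}}$. Then $\P_x(N_i=N)=\phi_N$, and given this event the angle of $X_{S_{b_i}}$ is uniform.

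Extend the cylinder to all heights $y\ge a_i$, which makes it a punctured disc. Let $\rho$ be the density of $dv$ for $y\le h/2$, and zero above. Let $\psi(y)$ equal $1$ for $y\le h/2$ and decrease linearly to $0$ at $h$. For $f$ vanishing at height $a_i$,
$$\int f^2\rho\le\frac1{\lambda_A}\int_N|\nabla(\psi f)|^2\le\frac2\lambda\Big(2\int|\nabla f|^2+\frac8{h^2}\int_{y\le h}f^2\Big)\le\frac{12}\lambda\int|\nabla f|^2.$$
The last step is the Poincar\'e inequality on vertical lines.

Let $\xi_N$ be the integral of $\rho$ along flat Brownian motion, started uniformly at height $b_i$ and stopped at height $a_i$. It is the difference of the two functionals in Lemma \ref{disc} for the discs $\{y>a_i\}$ and $\{y>b_i\}$. Both have mean at most $\phi_N^{-1}\int_Ng\,dv$. Therefore
$$\sum_N\phi_N\Var\xi_N\le48(2\tau+|M|)/\lambda .$$

Call a path \emph{good} if, for every $i\ge1$, it does not reach the level $Rb_i/2$ between the times $S_{b_i}$ and $T$. Optional stopping for $g(X)$ shows that this fails with probability at most $4p/R$. On good paths $S_{a_i}-S_{b_i}=\xi_{N_i}$, under the coupling given by conformal invariance.

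d) \emph{Good paths have at most $2^p$ sequences $(N_1,\dots,N_k)$.} We may assume $k\ge1$. Cut $M$ along all components of the curves $\{g=b_i\}$, $1\le i\le k$. Each of these components corresponds to one tube. Form the graph whose vertices are the pieces and whose edges are these components. Cutting only along the edges outside a spanning tree leaves $M$ connected. So there are at most $p$ such edges, and the cycle space of the graph has at most $2^p$ elements.

By the maximum principle, $\{g>b_1\}$ is a single piece, and so is $\{g<b_k\}\cup(M\setminus\Omega)$. Between $S_{b_i}$ and $S_{b_{i+1}}$, a good path stays in $\{b_{i+1}\le g\le Rb_i\}$. This set retracts along the tubes onto $\{b_{i+1}\le g\le b_i\}$. So the curves of $N_i$ and $N_{i+1}$ bound a common piece.

Thus $(N_1,\dots,N_k)$ is a simple path between two fixed vertices. Any two such paths differ by an element of the cycle space, which proves the claim.

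e) \emph{Conclusion.} Let $\mathscr T$ be the set of numbers $\E_xS_{a_0}+\sum_i\E\xi_{N_i}$, as $(N_1,\dots,N_k)$ ranges over the sequences in d). It has at most $2^p$ elements. Take $R=4+16p/\eps$. By b), c), \eqref{yy} and the inequalities of Markov and Chebyshev, there is $r=C_{p,\eps}\sqrt{\tm/\lambda}$ such that
$$\P_x(\operatorname{dist}(T,\mathscr T)\ge r)\le\eps/2.$$
Take the intervals of radius $r+s$ centred at the points of $\mathscr T$. Their complement has at most $2^p+1$ components. By \eqref{hm}, the total decrease of $d_x$ on these is at most $\eps/2+6(2^p+1)e^{-\lambda s/2}$. Choose $s=C'_{p,\eps}/\lambda$ to get the first assertion.

For $p=0$, the single interval obtained for $\eps/2$ contains both $t_x(\eps)$ and $t_x(1-\eps)$. Taking the supremum over $x$ finishes the proof.
\end{proof}

\begin{exa}\label{gen}
The number $2^p$ cannot be lowered. Let $L\to\infty$, and start from the flat cylinder $(\R/\Z)\times[1,\infty)$ with coordinates $(\theta,y)$. For $1\le j\le p$, slit it along $\{0,\frac12\}\times[L^{2j},L^{2j+1}]$, and reglue so that over these heights it consists of two cylinders of circumference $1/2$. Add a point $x$ at infinity, and glue a disc $A$ along $y=1$. This gives a Riemann surface of genus $p$, on which $y$ is harmonic off $A\cup\{x\}$.

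Use the area element $\beta y^{-2}d\theta\,dy$ for $y\le L^{2p+2}$, and zero above. Here $\beta=1+2^{-j}$ on one of the two cylinders of the $j$-th pair, and $\beta=1$ elsewhere. On $A$ use a fixed smooth extension, of area $3$. For each $L$, this area element is an $L^2$ limit of smooth positive ones that agree with it near $A$. The estimates below are stable under this approximation, because Green functions are bounded in $L^2$ and $H^1\subset L^4$.

a) Let $\nu$ be the uniform law on $\partial A$, which is the law of $X_{T_A}$ under $\P_x$. Hardy's inequality on vertical lines, with the Poincar\'e and trace inequalities on $A$, gives
$$\int(f-\nu(f))^2dv\le C\int|\nabla f|^2dv$$
uniformly in $L$. So $\lambda$ is bounded below, and \eqref{en} and \eqref{hm} hold with other constants.

b) In the clock with $\beta\equiv1$, the process $\log y$ has generator $\partial^2-\partial$ and is reflected at $(2p+2)\log L$. On the scale $\log L$ it therefore descends at unit speed. Hence, in probability,
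$$T_A/\log L=2p+2+\sum_{j=1}^p2^{-j}\eta_j+o(1),$$
where $\eta_j\in\{0,1\}$ indicates whether the height $L^{2j+1/2}$ is first reached in the cylinder with $\beta>1$.

While the height falls from $L^{2j+7/4}$ to $L^{2j+3/2}$, the process stays in an undivided cylinder with probability tending to one. So its angle becomes asymptotically uniform given the past. Rotation by $1/2$ is a conformal symmetry that exchanges the two cylinders of each pair. The $\eta_j$ are therefore asymptotically independent fair coins. By a), $d_x(t\log L)$ converges to a staircase with $2^p$ equal steps.

c) Finally, $\tm=O(\log L)$. Indeed, $\sup_z\E_zT_A=O(\log L)$ by b). For $z\in A$ we have $P_1(z,\cdot)\ge c\,\pi|_A$, since the metric near $A$ is fixed. Every set $S$ with $\pi(S)>1/2$ has $\E_\pi T_S\le1/\lambda$, so repeated trials give $\sup_z\E_zT_S=O(\log L)$. Now apply \eqref{hm} from each starting point.

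The intervals of Theorem \ref{sur} thus have length $O(\sqrt{\log L})$, and $2^p$ of them are needed when $\eps<2^{-p}$.
\end{exa}

\begin{thebibliography}{99}\small
\bibitem{bb} E. Babson, I. Benjamini, Cut sets and normed cohomology with applications to percolation, Proc. Amer. Math. Soc. 127 (1999).
\bibitem{bhp} R. Basu, J. Hermon, Y. Peres, Characterization of cutoff for reversible Markov chains, Ann. Probab. 45 (2017).
\bibitem{dsc} P. Diaconis, L. Saloff-Coste, Separation cut-offs for birth and death chains, Ann. Appl. Probab. 16 (2006).
\bibitem{dlp} J. Ding, E. Lubetzky, Y. Peres, Total variation cutoff in birth-and-death chains, Probab. Theory Related Fields 146 (2010).
\bibitem{de} A. Douady, C. J. Earle, Conformally natural extension of homeomorphisms of the circle, Acta Math. 157 (1986).
\bibitem{gm} Y. Gong, Y.-H. Mao, Hitting time distributions for denumerable birth and death processes, arXiv:1007.1039.
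\bibitem{ha} E. Haeusler, On the rate of convergence in the central limit theorem for martingales with discrete and continuous time, Ann. Probab. 16 (1988).
\bibitem{he} J. Hermon, A technical report on hitting times, mixing and cutoff, ALEA 15 (2018).
\bibitem{hs} J. Hersch, Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes, C. R. Acad. Sci. Paris 270 (1970).
\bibitem{km} S. Karlin, J. McGregor, Coincidence properties of birth and death processes, Pacific J. Math. 9 (1959).
\bibitem{ke} J. Keilson, Markov Chain Models: Rarity and Exponentiality, Springer, 1979.
\bibitem{lp} D. A. Levin, Y. Peres, Markov Chains and Mixing Times, 2nd ed., Amer. Math. Soc., 2017.
\bibitem{lyp} R. Lyons, Y. Peres, Probability on Trees and Networks, Cambridge Univ. Press, 2016.
\bibitem{mv} V. G. Maz'ya, I. E. Verbitsky, Capacitary inequalities for fractional integrals, with applications to partial differential equations and Sobolev multipliers, Ark. Mat. 33 (1995).
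\bibitem{ps} F. Pedrotti, J. Salez, The local product condition implies cutoff, arXiv:2607.05345.
\bibitem{s1} J. Salez, Universality of cutoff for exclusion with reservoirs, Ann. Probab. 51 (2023).
\bibitem{s2} J. Salez, Cutoff for non-negatively curved diffusions, Invent. Math. (2025).
\bibitem{st} D. A. Spielman, S.-H. Teng, Spectral partitioning works: planar graphs and finite element meshes, Linear Algebra Appl. 421 (2007).
\bibitem{ti} \'A. Tim\'ar, Boundary-connectivity via graph theory, Proc. Amer. Math. Soc. 141 (2013).
\bibitem{yy} P. C. Yang, S.-T. Yau, Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds, Ann. Scuola Norm. Sup. Pisa 7 (1980).
\end{thebibliography}

\end{document}
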